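# The Linear Ramp for Large Quantum Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves Berry's diagonal approximation for quantum graphs without back-scattering on expanders of bounded degree and logarithmic girth. The graph and its vertex scattering matrices are deterministic. The analysis uses the characteristic function of the empirical spectral distribution of the $N\times N$ bond scattering matrix $U$. For $C\log N\le t\le N^{1-\varepsilon}$, the form factor $E|\operatorname{tr}U^t|^2$ is shown to be asymptotic to $2t$ in the time-reversal invariant case and to $t$ in the magnetic case, and $\operatorname{tr}U^t$ is asymptotically complex Gaussian. As an application, smooth eigenvalue counts of an individual metric graph have the GOE variance in windows holding as few as $N^{\varepsilon}$ levels. In addition, all eigenvectors of $U$ are completely delocalized with high probability.

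## 1. Introduction

The energy levels of a quantum system with chaotic classical dynamics are expected to fluctuate like the eigenvalues of a random matrix. This is the conjecture of Bohigas, Giannoni and Schmit (1984). Since Kottos and Smilansky (1999), quantum graphs have been a standard model on which to study it. Tanner (2001) conjectured that a large graph has random matrix statistics whenever its classical Markov chain mixes fast enough.

Suppose that a graph has $N$ directed edges, called bonds. Waves on it are propagated by a unitary matrix $U=SZ$. The fixed matrix $S$ describes scattering at the vertices, and the diagonal matrix $Z$ holds the phases acquired along the bonds. For rationally independent edge lengths, averaging over the wave number is the same as averaging over independent uniform phases. The first prediction of the conjecture is the linear ramp
$$
K_N(t):=E|\operatorname{tr}U^t|^2\sim\kappa t,\qquad \log N\ll t\ll N, \tag{1.1}
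$$
where $\kappa=2$ with time-reversal symmetry and $\kappa=1$ without it.

The argument of Berry (1985) obtains (1.1) by expanding the trace over periodic orbits and pairing each orbit only with itself and its reversal. The absolute values of the discarded terms have a sum that grows exponentially in $t$. Termwise estimates therefore stop at the Ehrenfest time, which is of order $\log N$.

Further terms of the expansion were identified by Sieber and Richter (2001) and, for graphs, by Berkolaiko, Schanz and Whitney (2002). Gnutzmann and Altland (2004) and Pluhař and Weidenmüller (2014) derived universality by supersymmetry. These derivations do not bound the remainder rigorously. For the graphs without back-scattering of Harrison, Smilansky and Winn (2007), Brammall and Winn (2016) proved quantum ergodicity by following the dynamics for a logarithmic time.

Polynomial scales have been reached in models with more randomness. Cipolloni, Erdős and Schröder (2023) computed the form factor of Wigner matrices for $t\ll N^{5/11}$. Huang and Yau (2024) proved delocalization for adjacency matrices of random regular graphs. The closest work is a recent preprint of Maltsev and Osman, cited here from memory. It obtains the random matrix variance of linear statistics of quantum graphs on polynomial mesoscopic scales, after averaging over a random regular graph or over Haar vertex matrices. We know of no earlier proof of (1.1) at polynomial times for a given graph of bounded degree with given vertex matrices.

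Our starting point is an idea that Pan, Gao, Yang and Guo (2012) used for testing independence. They replace an empirical spectral distribution by its characteristic function, magnify the fluctuation by the dimension, and study its squared modulus. For $U$, this produces the form factor. Their contour integral argument treats bounded $t$. To let $t$ grow, we use the fact that the characteristic function is here a polynomial in the phases. Its second moment turns out to be an exact weighted return probability of a classical walk with memory.

This proves (1.1) up to $N^{1-\varepsilon}$ for the class of graphs described below. Times comparable with $N$, and hence the full conjecture, are not reached.

Section 2 states the assumptions and the main theorem. Section 3 gives explicit examples and treats the spectrum of a single metric graph. Section 4 concerns eigenvectors, and Section 5 concludes. The proofs are in the Appendix.

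## 2. Theory and Methodology

Let $G$ be a finite simple graph with $N$ bonds, two for each edge. A bond $b$ runs from the vertex $b^-$ to the vertex $b^+$, and its reversal is $\bar b$. Write $a\to b$ if $a^+=b^-$ and $b\ne\bar a$. A *path* is a sequence of bonds $x_0\to x_1\to\cdots$, so paths never backtrack.

The constants $d\ge3$ and $\rho,\gamma\in(0,1)$ are fixed throughout.

**Assumption 1.** All degrees are at most $d$. The $N\times N$ matrix $S$ is unitary, $S_{ba}=0$ unless $a\to b$, and $P(a,b):=|S_{ba}|^2\le\rho$.

The matrix $P$ is doubly stochastic and defines the classical dynamics.

**Assumption 2.** There are integers $h,\ell$ with $\gamma\log N\le h\le\ell\le\gamma^{-1}\log N$ such that every cycle of $G$ has more than $2h$ edges and
$$
\max_{a,b}|P^\ell(a,b)-N^{-1}|\le N^{-2}.
$$

**Assumption 3.** $U=SZ$, where $Z=\operatorname{diag}(z_b)$ and each $z_b$ is uniform on the unit circle. One of the following holds.

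- *Magnetic case, $\kappa=1$.* All the $z_b$ are independent.
- *Time-reversal invariant case, $\kappa=2$.* We have $S_{ba}=S_{\bar a\bar b}$ and $z_b=z_{\bar b}$, and different edges have independent phases.

Let $e^{i\theta_1},\dots,e^{i\theta_N}$ be the eigenvalues of $U$. The characteristic function of the empirical distribution of the $\theta_j$ is
$$
s_N(t)=\frac1N\sum_{j=1}^Ne^{it\theta_j}=\frac1N\operatorname{tr}U^t,\qquad t=1,2,\dots
$$
It has mean zero, and $K_N(t)=N^2E|s_N(t)|^2$. Put
$$
\delta_t=t/N+\rho^h.
$$
Note that $\rho^h\le N^{-c}$ with $c=\gamma\log(1/\rho)$.

**Theorem 1.** *Let Assumptions 1–3 hold and let $\varepsilon\in(0,1)$. There is $C=C(d,\rho,\gamma,\varepsilon)$ such that the following hold for $N\ge C$ and $C\log N\le t\le N^{1-\varepsilon}$.*

*1) The form factor satisfies*
$$
\Big|\frac{K_N(t)}{\kappa t}-1\Big|\le(\log N)^C\delta_t. \tag{2.1}
$$

*2) Along any sequence of such graphs and times with $N\to\infty$, the variable $Ns_N(t)/\sqrt{\kappa t}$ converges in distribution to a standard complex Gaussian. In particular, $N^2|s_N(t)|^2/(\kappa t)$ converges to the exponential law with mean one.*

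**Remark 1.** A logarithmic lower limit on $t$ is necessary, because $s_N(t)=0$ for $1\le t\le2h$. For $\kappa=2$, random matrix theory predicts the relative correction $-t/N$. The first term of $\delta_t$ thus has the predicted order.

The proof has three steps. First, we expand the entries of $U^t$ into monomials in the phases. The squared coefficients form the law of the position and occupation numbers of a classical walk. This walk follows $P$ except at vertices where its own trajectory branches, so all interference is confined to those vertices. Second, we show that no rule of motion at those vertices can prevent equidistribution before time $N^{1-\varepsilon}$. Third, an exact sum rule converts return probabilities into $K_N(t)$.

**Remark 2.** Classical processes with prescribed quantum marginals go back to Bell (1984), and Aaronson (2005) constructed them from network flows. Reading Fourier indices as a record of the past is the device of Zhandry (2019). Beamond, Cardy and Chalker (2002) mapped network models of another symmetry class to walks with memory. The sum rule is an exact form of the semiclassical relation of Argaman, Imry and Smilansky (1993).

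## 3. Applications to Ramanujan graphs and individual metric graphs

**Example 3.1.** Let $G$ be $d$-regular and equi-transmitting, which means $P(a,b)=1/(d-1)$ whenever $a\to b$. Suppose that all adjacency eigenvalues $\mu$ other than the largest satisfy $|\mu|\le d-c_1$ for a fixed $c_1>0$.

By Lubetzky and Peres (2016, Proposition 3.1), $(d-1)P$ is unitarily equivalent to a block diagonal matrix. There is one block $d-1$, there are blocks $\pm1$, and each such $\mu$ gives a triangular $2\times2$ block whose diagonal entries are the roots of $x^2-\mu x+d-1$. These roots have modulus bounded away from $d-1$. Hence the mixing condition holds with $\ell=O(\log N)$.

For an explicit family, fix a prime $p\equiv1\pmod4$. Let $q\equiv1\pmod4$ run over large primes modulo which $p$ is a square. Lubotzky, Phillips and Sarnak (1988) construct $(p+1)$-regular graphs on $q(q^2-1)/2$ vertices with $|\mu|\le2\sqrt p$ and girth at least $2\log_pq$. At each vertex use the Paley conference matrix of order $p+1$, divided by $\sqrt p$. It is symmetric and orthogonal, with zero diagonal. Theorem 1 applies to these graphs with either value of $\kappa$.

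**Example 3.2.** Give the edges rationally independent lengths in $[1,2]$. Let $\lambda_b=\lambda_{\bar b}$ be the length of $b$, and let $\bar\lambda=N^{-1}\sum_b\lambda_b$. Put $U(k)=S\operatorname{diag}(e^{ik\lambda_b})$.

The spectrum $\{k_j\}$ of the metric graph consists of the real $k$ for which $1$ is an eigenvalue of $U(k)$, counted with multiplicity. For the Paley matrices above, the nonzero $k_j^2$ are the positive eigenvalues of a self-adjoint Laplacian.

Let $f$ be a fixed real function such that $\hat f(\xi)=\int f(x)e^{i\xi x}dx$ is smooth with compact support. Define
$$
\mathcal N(k)=\sum_jf\Big(\frac{k_j-k}{\eta}\Big)-\frac{N\bar\lambda\eta}{2\pi}\hat f(0).
$$

**Theorem 2.** *Let Assumptions 1 and 2 hold, with $S_{ba}=S_{\bar a\bar b}$. Fix $\varepsilon>0$ and let $N^{-1+\varepsilon}\le\eta\le N^{-1/2-\varepsilon}$. Then, as $N\to\infty$,*
$$
\lim_{M\to\infty}\frac1M\int_0^M\mathcal N(k)^2dk\ \longrightarrow\ \frac1{\pi^2}\int_0^\infty\xi|\hat f(\xi)|^2d\xi .
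$$

The limit is the GOE variance. No object in this statement is random.

## 4. Delocalization of eigenvectors

Following the dynamics up to the girth shows that a unit eigenvector of $U$ has squared entries $O(1/\log N)$. The walk constructed for Theorem 1 improves this to the optimal power of $N$.

**Theorem 3.** *Let Assumptions 1–3 hold, and let $\varepsilon\in(0,1)$ and $D>0$. There is $C=C(d,\rho,\gamma,\varepsilon,D)$ such that for $N\ge C$, with probability at least $1-N^{-D}$, every unit eigenvector $x$ of $U$ satisfies*
$$
\max_b|x_b|^2\le CN^{-1+\varepsilon}.
$$

## 5. Conclusions

The characteristic function of the empirical spectral distribution of a quantum graph can be analysed through a classical walk, with no orbit pairs discarded. For expanders of logarithmic girth without back-scattering, this gives the linear ramp, Gaussian fluctuations, the GOE variance of smooth counts and complete delocalization.

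The argument does not cover times of order $N$, graphs with short cycles, or vertex conditions with back-scattering such as Neumann conditions. In those cases the walk can meet branching vertices often, and more information on its motion there would be needed.

## 6. Appendix

We write $x\prec y$ if $|x|\le(\log N)^Cy$ for large $N$, where $C$ depends only on the fixed parameters. The symbol $E$ refers to the phases, while $\mathbb P$ and $\mathbb E$ refer to the walk.

Every subgraph with at most $2h$ edges is a forest. This gives two facts.

**(F1)** A path with at most $2h$ bonds meets no vertex twice.

**(F2)** There is at most one path $a=x_0\to\dots\to x_h=b$. Consequently $P^j(a,b)\le\rho^h$ for all $j\ge h$.

### A.1 Some useful lemmas

Index the independent phases, and let $[b]$ be the index of the phase carried by $b$. Each index is carried by $\kappa$ bonds. Let $\mathbf e_b$ be the unit multi-index at $[b]$. Expand
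$$
(U^t)_{ba}=\sum_{a=x_0\to\dots\to x_t=b}\ \prod_{s<t}S_{x_{s+1}x_s}z_{x_s}=\sum_{\mathbf n}\psi^a_t(b,\mathbf n)z^{\mathbf n},
\qquad
\operatorname{tr}U^t=\sum_{|\mathbf n|=t}c_{\mathbf n}z^{\mathbf n}.
$$
The monomials $z^{\mathbf n}$ are orthonormal.

**Lemma 1.** *Let $\sigma$ be a unitary matrix with zero diagonal, and let $\phi$ be a vector. There is a nonnegative matrix with zero diagonal whose row sums are $x_i=|\phi_i|^2$ and whose column sums are $y_i=|(\sigma\phi)_i|^2$.*

*Proof.* Both totals equal $M=\|\phi\|^2$. By the max-flow min-cut theorem, it suffices that each set of rows have mass at most that of the columns available to it. Two or more rows have all columns available. For a single row $i$ we need $x_i\le M-y_i$. This holds because Cauchy–Schwarz gives $y_i=|\sum_{j\ne i}\sigma_{ij}\phi_j|^2\le M-x_i$. ∎

Consider a random sequence of bonds $X_0,\dots,X_T$ with natural filtration $\mathcal F_t$, and put $v_t=X_t^+$. Call the time $t$ *exceptional* if $X_0,\dots,X_t$ use at least three different edges at $v_t$. Otherwise call it *ordinary*.

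The sequence is a *guided walk* if the following two conditions hold.

- The times are divided deterministically into one or two intervals, called *runs*. On each run the sequence is a path with a prescribed first bond.
- If $t$ is ordinary and is not the last time of its run, then $\mathbb P(X_{t+1}=b\mid\mathcal F_t)=P(X_t,b)$.

The *age* of a time is its distance from the start of its run.

**Lemma 2.** *(i) For each bond $a$ there is a guided walk with one run and $X_0=a$ such that, with $\mathbf n_t=\sum_{s<t}\mathbf e_{X_s}$,*
$$
\mathbb P_a(X_t=b,\ \mathbf n_t=\mathbf n)=|\psi_t^a(b,\mathbf n)|^2\quad\text{for all }t,b,\mathbf n. \tag{A.1}
$$

*(ii) Given $t$ and $a'$, the run $X_0,\dots,X_t$ can be followed by a second run $X'_0=a',\dots,X'_t$ so that the whole is a guided walk and*
$$
\mathbb P_{a,a'}(X_t=b,\ X'_t=b')=E\big|(U^t)_{ba}(U^t)_{b'a'}\big|^2 .
$$

*Proof.* (i) Identity (A.1) holds at time $0$. Suppose that it holds at time $s$. Fix a vertex $v$ and a multi-index $\mathbf n$. For bonds $x$ entering $v$, put $\phi(x)=\psi^a_s(x,\mathbf n-\mathbf e_x)$. Then $\mathbb P(X_s=x,\mathbf n_{s+1}=\mathbf n)=|\phi(x)|^2$. For bonds $b$ leaving $v$,
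$$
\psi^a_{s+1}(b,\mathbf n)=\sum_{x^+=v}S_{bx}\phi(x). \tag{A.2}
$$
The block of $S$ in (A.2), indexed by the edges at $v$, is unitary with zero diagonal. Let $\pi(x,b)$ be the matrix supplied by Lemma 1. When $X_s=x$ and $\mathbf n_{s+1}=\mathbf n$, choose $X_{s+1}=b$ with probability $\pi(x,b)/|\phi(x)|^2$. This step does not backtrack, and (A.1) holds at time $s+1$.

Now suppose that $s$ is ordinary. We claim that $\phi$ has only one nonzero entry. This is clear if only one edge at $v$ has been used. Otherwise exactly two edges $e,e'$ at $v$ have been used.

If $\phi(x)\ne0$, some path from $a$ to $x$ has the edge counts specified by $\mathbf n$. Each of its passages through $v$ uses $e$ once and $e'$ once. The difference of the two counts therefore comes only from the first bond $a$, if it leaves $v$, and from the last bond $x$. Since $a$ and $\mathbf n$ are given, $x$ is determined. This proves the claim, and the transition probability is then $|S_{bx}|^2=P(x,b)$.

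(ii) For each value $b$ of $X_t$, the coefficients of $(U^t)_{ba}(U^s)_{b'a'}$ satisfy recursion (A.2) in $(s,b',\mathbf n)$. At $s=0$ their squared moduli give the law of $(X_t,a',\mathbf n_t)$. Repeat the construction with these coefficients, adding $\mathbf e_{X'_s}$ to the multi-index at each step.

A nonzero $\phi(x)$ now requires a path from $a$ to $b$ and a path from $a'$ to $x$, with total edge counts specified by $\mathbf n+\mathbf e_b$. These are the counts of the walk so far. Since $a,b,a'$ are given, the same argument determines $x$ at ordinary times. Summing over $\mathbf n$ gives the formula. ∎

Write $n_t[a]$ for the coordinate of $\mathbf n_t$ at $[a]$.

**Lemma 3.** *For $t\ge1$ and any function $g$ of the multi-index,*
$$
\sum_{|\mathbf n|=t}|c_{\mathbf n}|^2g(\mathbf n)=\kappa t\sum_a\mathbb E_a\Big[\frac{g(\mathbf n_t)}{n_t[a]};\ X_t=a\Big]. \tag{A.3}
$$
*In particular, $K_N(t)\le\kappa tN$.*

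*Proof.* Let $\partial_a$ be $-i$ times the derivative in the argument of the phase $[a]$, so that $\partial_az^{\mathbf n}=n_{[a]}z^{\mathbf n}$. If $\kappa=2$, reversing closed paths gives $(U^t)_{aa}=(U^t)_{\bar a\bar a}$. In both cases, cyclicity of the trace then gives
$$
\partial_a\operatorname{tr}U^t=\kappa t\,(U^t)_{aa}. \tag{A.4}
$$
Thus $\psi_t^a(a,\mathbf n)=n_{[a]}c_{\mathbf n}/(\kappa t)$. Insert this in (A.1) and use $\sum_an_{[a]}=\kappa t$. ∎

The next lemma is the main estimate. It holds for every guided walk, whatever the walk does at exceptional times.

**Lemma 4.** *Fix $\varepsilon,D>0$. There are a constant $R$ and a number $\Lambda\prec1$ such that the following holds with $L=R\ell$ and $N$ large. Every guided walk with $T\le3N^{1-\varepsilon}$ admits decreasing events $\mathcal G_t\in\mathcal F_t$ with $\mathbb P(\mathcal G_T)\ge1-N^{-D}$ such that, for all $b$,*
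$$
\mathbb P(\mathcal G_t,\ X_t=b\mid\mathcal F_{t-h})\le\Lambda\rho^h\quad\text{if }t\text{ has age at least }h, \tag{A.5}
$$
$$
\mathbb P(\mathcal G_t,\ X_t=b\mid\mathcal F_{t-L})\le\Lambda/N\quad\text{if }t\text{ has age at least }L. \tag{A.6}
$$

*Proof.* Choose, in this order,
$$
\nu=\lceil(D+4)/\varepsilon\rceil,\qquad R\ge2(\nu+D+5)/c\ \text{ an even integer},
$$
$$
m=\lceil2R(\nu+2)\gamma^{-2}\rceil+\nu+3,\qquad J=2m^3 .
$$
None of these depends on $N$. Put $\Lambda=2(1+dL)^J$.

Let $W_t$ be the set of times in $[t-L,t)$ that lie in the run of $t$. Let $\mathcal G_t$ be the event that, for every $s\le t$:

- (G1) $W_s$ contains at most $J$ exceptional times;
- (G2) if $s$ has age at least $L$, then $W_s$ contains $\ell$ consecutive ordinary times.

*Step 1: the two bounds.* Let $A(a,b)=\mathbf 1\{a\to b\}$. Its row and column sums are at most $d$. Take $s\le t$ in one run and a set $\mathcal J\subset[s,t)$. Given $\mathcal F_s$, consider the event that the walk follows $x_s,\dots,x_t$ and that its exceptional times in $[s,t)$ form the set $\mathcal J$. Its conditional probability is at most
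$$
\prod_{r\in\mathcal J}A(x_r,x_{r+1})\prod_{r\in[s,t)\setminus\mathcal J}P(x_r,x_{r+1}). \tag{A.7}
$$
When $t-s\le L$, we have $\sum_{|\mathcal J|\le J}d^{|\mathcal J|}\le\Lambda/2$.

If $t-s=h$, (F2) leaves at most one path to $b$. Since $\rho\ge1/d$, its weight (A.7) is at most $\rho^hd^{|\mathcal J|}$. This gives (A.5).

If $t-s=L$, sum (A.7) over the intermediate bonds. By (G2), the resulting matrix product contains a factor $P^\ell$, whose entries are at most $2/N$. Use row sums to the left of this factor and column sums to its right. The sum is at most $2d^{|\mathcal J|}/N$, which gives (A.6).

It remains to prove $\mathbb P(\mathcal G_{t-1}\setminus\mathcal G_t)\prec N^{-D-3}$, since we may then sum over $t$. We may assume that $W_t=[w,t)$ is nonempty. Let $H$ be the set of times $r<w$ at which $X_r$ shares a vertex with the path $(X_s)_{s\in W_t}$. Let $\mathcal B$ be the event that $H$ contains $\nu$ times of age at least $L$ with mutual distances at least $L$.

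*Step 2: few earlier stretches meet the current one.* Fix a possible value $\omega$ of $(X_s)_{s\in W_t}$. At most $2d(L+1)$ bonds share a vertex with $\omega$. Consider the event that $\mathcal G_w$ holds and that this fixed set of bonds is visited at $\nu$ times before $w$, with ages and distances as above. The event belongs to $\mathcal F_w$. By repeated use of (A.6), its probability is at most $(2d(L+1)T\Lambda/N)^\nu$.

Given $\mathcal F_w$, the probability that $\mathcal G_{t-1}$ holds and the walk follows $\omega$ is at most the sum of (A.7) over $|\mathcal J|\le J$. This bound is deterministic, and its sum over all $\omega$ is at most $N\Lambda$. Hence
$$
\mathbb P(\mathcal G_{t-1}\cap\mathcal B)\le N\Lambda\big(2d(L+1)T\Lambda/N\big)^\nu\prec N^{-D-3}.
$$

Suppose from now on that $\mathcal B$ fails. Among the times in $H$ of age at least $L$, take a maximal set with mutual distances at least $L$. Add the starting times of the runs and the time $t-1$. This gives at most $\nu+2$ *centres*. Let $I$ be the set of times before $t$ at distance less than $L$ from a centre. Then
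$$
H\cup W_t\subset I,\qquad|I|\le2L(\nu+2).
$$

*Step 3: (G1) holds at $t$.* The set $I$ consists of at most $\nu+3$ intervals, each within a run. It can be cut into at most $m$ pieces, each a path of at most $h$ bonds. By (F1), no piece meets a vertex twice.

The union of two pieces is a forest with at most four leaves, so it has at most two vertices of degree three or more. A vertex of degree three or more in the union of all the pieces is either an end of a piece or has degree three or more in the union of some two. There are thus at most $2m+m(m-1)\le2m^2$ such vertices.

If $s\in W_t$ is exceptional, then $v_s$ is one of these vertices, because $H\cup W_t\subset I$. Each piece arrives at a given vertex at most once. So $W_t$ contains at most $2m^3=J$ exceptional times.

*Step 4: (G2) rarely fails at $t$.* Suppose that it fails, and split $W_t$ into $R$ blocks of length $\ell$. Each block contains an exceptional time. Pick one, $s_i$, in block number $2i$, for $1\le i\le R/2$.

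The vertex $v_{s_i}$ lies on an earlier bond $X_r$ with $r\in I$. If $r$ is in the same run, (F1) gives $r\le s_i-h$. If not, the same inequality holds because $r<w$.

Fix the centres, in at most $N^{\nu+2}$ ways, and the times $s_i$, in at most $\ell^{R/2}$ ways. Then $X_{s_i}$ must belong to an $\mathcal F_{s_i-h}$-measurable set of at most $2d|I|$ bonds. Also $s_i-h\ge s_{i-1}$. By repeated use of (A.5), the probability that $\mathcal G_{t-1}$ holds while both $\mathcal B$ and (G2) fail is at most
$$
N^{\nu+2}\big(4d\ell L(\nu+2)\Lambda N^{-c}\big)^{R/2}\prec N^{-D-3}.
$$
This completes the proof. ∎

**Lemma 5.** *Take $D=4$ in Lemma 4, and let $3L\le t\le N^{1-\varepsilon}$. The walks of Lemma 2 satisfy:*

*(a) $\mathbb P_a(s\text{ is exceptional})\prec\delta_t$ for $2L\le s\le t$;*

*(b) $\mathbb P_a(X_t=a,\ n_t[a]\ge2)\prec\delta_t/N$;*

*(c) $\mathbb P_a(X_t=a)-1/N\prec\delta_t/N$;*

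*(d) $\sum_{a,a'}\mathbb P_{a,a'}(X_t=a,\ X'_t=a')-1\prec\delta_t$.*

*Proof.* For $2L\le s\le t$, put
$$
q_s(v)=\mathbb P_a(v_r=v_s=v\text{ for some }r<s).
$$
By (F1), only $r\le s-h$ can occur. Lemma 4 bounds $\mathbb P_a(\mathcal G_s,\ v_r=v_s=v)$ by
$$
\frac{d\Lambda}{N}\times
\begin{cases}
\mathbb P_a(v_r=v),& r<h,\\
d\Lambda\rho^h,& h\le r<L\ \text{ or }\ s-L<r\le s-h,\\
d\Lambda/N,& L\le r\le s-L.
\end{cases}
$$
Summing over $r$ and adding $N^{-4}$, we get
$$
q_s(v)\prec\frac1N\Big(\delta_t+\sum_{r<h}\mathbb P_a(v_r=v)\Big). \tag{A.8}
$$

(a) At the first arrival at a vertex, the only edges used there are that of the arriving bond and possibly that of $X_0$. An exceptional time is therefore a repeated arrival. Sum (A.8) over $v$.

(b) On this event, $X_r\in\{a,\bar a\}$ for some $1\le r<t$, and (F1) gives $r\le t-2h$. So the arrival at $a^-$ at time $t-1$ is a repeated one, and the probability is at most $q_{t-1}(a^-)$. For $v=a^-$ the sum in (A.8) vanishes, again by (F1).

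(c) Let $p_s(b)=\mathbb P_a(X_s=b)$. The walk deviates from $P$ only at exceptional times, so
$$
|p_{s+1}(b)-(p_sP)(b)|\le\mathbb P_a(s\text{ is exceptional},\ v_s=b^-)\le q_s(b^-).
$$
Telescoping over the last $\ell$ steps and using Assumption 2 gives
$$
|p_t(a)-N^{-1}|\le N^{-2}+\sum_{j=0}^{\ell-1}\sum_bq_{t-1-j}(b^-)P^j(b,a). \tag{A.9}
$$
Insert (A.8). Since $\sum_bP^j(b,a)=1$, it suffices to check that, for $r<h$,
$$
\sum_b\mathbb P_a(v_r=b^-)P^j(b,a)\le d\rho^h. \tag{A.10}
$$
For $j\ge h$ this follows from (F2). For $j<h$, a nonzero term would give a path $b\to\dots\to a\to\dots\to X_r$ of $j+r+1<2h$ bonds that starts and ends at $b^-$. This contradicts (F1).

(d) Let $\mathcal E=\{X_t=a\}$. Apply the same telescoping to $p_s(b)=\mathbb P_{a,a'}(\mathcal E,\ X'_s=b)$, evaluated at $a'$. The main term is $\mathbb P_a(\mathcal E)(N^{-1}+O(N^{-2}))$. By (c), its sum over $a,a'$ differs from $1$ by $\prec\delta_t$.

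At an exceptional time of the second run, the current vertex $v$ is either a repeated arrival within that run or a vertex of the first run.

In the first case, the proofs of (A.8) and (A.10) apply with every event intersected with $\mathcal E$, which is determined before the second run starts. The contribution is $\prec\mathbb P_a(\mathcal E)\delta_t/N+N^{-4}$ for each pair $(a,a')$, and hence $\prec\delta_t$ in total.

In the second case, (A.6) bounds the probability by
$$
\frac{d\Lambda}{N}\,\mathbb P_a(\mathcal E,\ v\text{ lies on the first run})+N^{-4}.
$$
This bound does not depend on $a'$. Sum first over $a'$, using $\sum_{a'}P^j(b,a')=1$. Then sum over $b$, using that the first run has at most $t+2$ vertices. Finally sum over $j$ and $a$. The total is $\prec t/N$. ∎

### A.2 Proofs of main theorems

*Proof of Theorem 1.* Take $g=1$ in (A.3). This gives
$$
0\le\sum_a\mathbb P_a(X_t=a)-\frac{K_N(t)}{\kappa t}\le\sum_a\mathbb P_a(X_t=a,\ n_t[a]\ge2).
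$$
Part 1 follows from Lemma 5(b) and (c).

For part 2 we use Stein's method in its characteristic function form. Put $u_a=(U^t)_{aa}$ and $Y=(\kappa t)^{-1/2}\sum_au_a$. By Lemma 2 and Lemma 5(c) and (d),
$$
E\Big(\sum_a|u_a|^2-1\Big)^2\prec\delta_t. \tag{A.11}
$$
By Lemma 2(ii) and (A.6), $E|u_a|^4\prec N^{-2}$. A monomial of degree $2t$ can occur in $u_a^2$ only if its exponent at $[a]$ is at least two. It thus occurs for at most $2t$ bonds $a$. Applying Cauchy–Schwarz to each coefficient gives
$$
E\Big|\sum_au_a^2\Big|^2\le2t\sum_aE|u_a|^4\prec\frac tN. \tag{A.12}
$$
Let $w_a=\sum_{\mathbf n}\psi_t^a(a,\mathbf n)z^{\mathbf n}/n_{[a]}$, where only terms with $n_{[a]}\ge1$ occur. Then $\partial_aw_a=u_a$, and Lemma 5(b) gives
$$
\sum_aE|u_a-w_a|^2\prec\delta_t. \tag{A.13}
$$

For real $\xi$, put $F=e^{i\xi\operatorname{Re}Y}$ and $\chi(\xi)=EF$. By (A.4),
$$
\partial_aF=\tfrac{i\xi}2\sqrt{\kappa t}\,(u_a-\bar u_a)F.
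$$
The operator $\partial_a$ is symmetric on the torus, so $E[\bar u_aF]=E[\bar w_a\,\partial_aF]$. Therefore
$$
E[\bar YF]=\frac{i\xi}2E\Big[F\sum_a\bar w_a(u_a-\bar u_a)\Big].
$$
By (A.11)–(A.13) and Cauchy–Schwarz, the sum inside tends to $1$ in $L^1$. Hence $E[\bar YF]=\frac{i\xi}2(\chi(\xi)+o(1))$, uniformly in $\xi$. Replacing $\xi$ by $-\xi$ and conjugating gives the same formula for $E[YF]$.

It follows that $\chi'(\xi)=-\frac\xi2(\chi(\xi)+o(1))$, and so $\chi(\xi)\to e^{-\xi^2/4}$. Multiplying all phases by a common phase shows that the law of $Y$ is rotation invariant. Thus $Y$ converges to a standard complex Gaussian. ∎

*Proof of Theorem 2.* Write $\lambda_{\mathbf n}$ for the total length of the edges counted by $\mathbf n$. The eigenphases of $U(k)$ can be chosen analytic in $k$, with derivatives in $[1,2]$ whose sum is $N\bar\lambda$. Poisson summation along each of them gives the trace formula of Kottos and Smilansky (1999):
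$$
\mathcal N(k)=\frac\eta\pi\operatorname{Re}\sum_{t\ge1}\sum_{|\mathbf n|=t}c_{\mathbf n}\frac{\lambda_{\mathbf n}}t\hat f(\eta\lambda_{\mathbf n})e^{ik\lambda_{\mathbf n}}.
$$
Only $t\le C_f/\eta$ contribute. The frequencies $\lambda_{\mathbf n}$ are positive and distinct, so the mean square of $\mathcal N$ is
$$
\frac{\eta^2}{2\pi^2}\sum_t\sum_{|\mathbf n|=t}|c_{\mathbf n}|^2\Big(\frac{\lambda_{\mathbf n}}t\Big)^2|\hat f(\eta\lambda_{\mathbf n})|^2. \tag{A.14}
$$
Since $K_N(t)\le2tN$, the terms with $t\le N^{\varepsilon/2}$ contribute $O(\eta^2N^{1+\varepsilon})=o(1)$.

For the remaining terms we apply the lemmas with $\varepsilon/2$, and show that $\lambda_{\mathbf n}$ may be replaced by $t\bar\lambda$. Put
$$
\Delta_s=\sum_{r<s}(\lambda_{X_r}-\bar\lambda),\qquad Q=\sum_{j\ge0}P^j(\lambda-\bar\lambda).
$$
By Assumption 2, $P^\ell$ contracts the supremum norm of mean-zero functions by a factor $1/N$. Hence $\|Q\|_\infty\le2\ell$, and
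$$
\Delta_s=Q(X_0)-Q(X_s)+\sum_{r<s}\big(Q(X_{r+1})-PQ(X_r)\big).
$$
The summands are bounded by $4\ell$. Those at ordinary times are martingale differences, and Lemma 5(a) bounds the expected number of the others. So $\mathbb E_a|\Delta_{t-L}|\prec\sqrt t+t\delta_t$.

Since $|\Delta_t-\Delta_{t-L}|\le L$, estimate (A.6) gives
$$
\mathbb E_a\big[|\Delta_t|;\ X_t=a\big]\prec(\sqrt t+t\delta_t)/N .
$$
By (A.3), uniformly over the remaining $t$,
$$
\sum_{|\mathbf n|=t}|c_{\mathbf n}|^2\,\big|\lambda_{\mathbf n}/t-\bar\lambda\big|=o(t).
$$

The function $x\mapsto x^2|\hat f(\eta tx)|^2$ is Lipschitz on $[1,2]$, uniformly for $t\le C_f/\eta$. By Theorem 1, (A.14) therefore equals
$$
\frac{\eta^2}{\pi^2}\sum_{t\ge1}t\bar\lambda^2|\hat f(\eta t\bar\lambda)|^2+o(1).
$$
This is a Riemann sum for the stated integral. ∎

*Proof of Theorem 3.* We use the first-return generating function, as in Grünbaum, Velázquez, Werner and Werner (2013). Fix a phase index, and let $\Pi$ be the coordinate projection onto the $\kappa$ bonds carrying it. For $|\zeta|=1-\eta$ with $\eta=N^{-1+\varepsilon}$, define on the range of $\Pi$
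$$
\Gamma=\Pi(1-\zeta U)^{-1}\Pi,\qquad \Phi=\sum_{t\ge1}\zeta^t\,\Pi U\big((1-\Pi)U\big)^{t-1}\Pi .
$$
Splitting paths at their first return gives $\Gamma=(1-\Phi)^{-1}$. Unitarity gives $\Gamma+\Gamma^*\ge1$, which is equivalent to $\|\Phi\|\le1$.

Start the walk at one of these bonds, $a$, and let $\tau_n$ be the time of its $n$th return to them. The entries of $\Phi^n$ collect exactly the paths ending with an $n$th return. By (A.1), with $T=\lfloor N^{1-\varepsilon/2}\rfloor$,
$$
E\sum_b|(\Phi^n)_{ba}|^2=\sum_t|\zeta|^{2t}\,\mathbb P_a(\tau_n=t)\le\mathbb P_a(\tau_n\le T)+e^{-N^{\varepsilon/2}}.
$$

Successive returns are at least $2h$ steps apart, by (F1). Apply Lemma 4 with $\varepsilon/2$ and $D+3$. Use (A.5) for gaps shorter than $L$ and (A.6) for the others. This gives
$$
\mathbb P_a(\tau_n\le T)\le N^{-D-3}+\big(2\Lambda(L\rho^h+T/N)\big)^n .
$$
For a large fixed $n$, the right side is at most $2N^{-D-3}$. By Markov's inequality, $\|\Phi^n\|\le1/2$ outside an event of probability $O(N^{-D-3})$. In that case $\|\Gamma\|\le2n$.

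Take a union bound over all phase indices and the $N$ points $\zeta=(1-\eta)e^{2\pi ij/N}$. With probability at least $1-N^{-D}$, we have $\|\Gamma\|\le2n$ for all of them.

On this event, let $Ux=e^{i\theta}x$ with $\|x\|=1$. One of the points satisfies $|1-\zeta e^{i\theta}|\le2\eta$. For every bond $b$, the spectral theorem gives
$$
\frac{|x_b|^2}{4\eta}\le\frac{1-|\zeta|^2}{|1-\zeta e^{i\theta}|^2}\,|x_b|^2\le2\operatorname{Re}\big((1-\zeta U)^{-1}\big)_{bb}-1\le4n .
$$
Hence $|x_b|^2\le16nN^{-1+\varepsilon}$. ∎

## References

Aaronson, S. (2005). Quantum computing and hidden variables. *Phys. Rev. A* 71, 032325.

Argaman, N., Imry, Y. and Smilansky, U. (1993). Semiclassical analysis of spectral correlations in mesoscopic systems. *Phys. Rev. B* 47, 4440–4457.

Beamond, E. J., Cardy, J. and Chalker, J. T. (2002). Quantum and classical localization, the spin quantum Hall effect, and generalizations. *Phys. Rev. B* 65, 214301.

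Bell, J. S. (1984). Beables for quantum field theory. CERN preprint.

Berkolaiko, G., Schanz, H. and Whitney, R. S. (2002). Leading off-diagonal correction to the form factor of large graphs. *Phys. Rev. Lett.* 88, 104101.

Berry, M. V. (1985). Semiclassical theory of spectral rigidity. *Proc. R. Soc. Lond. A* 400, 229–251.

Bohigas, O., Giannoni, M.-J. and Schmit, C. (1984). Characterization of chaotic quantum spectra and universality of level fluctuation laws. *Phys. Rev. Lett.* 52, 1–4.

Brammall, M. and Winn, B. (2016). Quantum ergodicity for quantum graphs without back-scattering. *Ann. Henri Poincaré* 17, 1353–1382.

Cipolloni, G., Erdős, L. and Schröder, D. (2023). On the spectral form factor for random matrices. *Comm. Math. Phys.* 401; arXiv:2109.06712.

Gnutzmann, S. and Altland, A. (2004). Universal spectral statistics in quantum graphs. *Phys. Rev. Lett.* 93, 194101.

Grünbaum, F. A., Velázquez, L., Werner, A. H. and Werner, R. F. (2013). Recurrence for discrete time unitary evolutions. *Comm. Math. Phys.* 320, 543–569.

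Harrison, J. M., Smilansky, U. and Winn, B. (2007). Quantum graphs where back-scattering is prohibited. *J. Phys. A* 40, 14181–14193.

Huang, J. and Yau, H.-T. (2024). Spectrum of random $d$-regular graphs up to the edge. *Comm. Pure Appl. Math.* 77, 1635–1723.

Kottos, T. and Smilansky, U. (1999). Periodic orbit theory and spectral statistics for quantum graphs. *Ann. Phys.* 274, 76–124.

Lubetzky, E. and Peres, Y. (2016). Cutoff on all Ramanujan graphs. *Geom. Funct. Anal.* 26, 1190–1216.

Lubotzky, A., Phillips, R. and Sarnak, P. (1988). Ramanujan graphs. *Combinatorica* 8, 261–277.

Maltsev, A. and Osman, M. Mesoscopic linear statistics for two ensembles of quantum graphs. Preprint; cited from memory.

Pan, G., Gao, J., Yang, Y. and Guo, M. (2012). Independence test for high dimensional random vectors. arXiv:1205.6607.

Pluhař, Z. and Weidenmüller, H. A. (2014). Universal quantum graphs. *Phys. Rev. Lett.* 112, 144102.

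Sieber, M. and Richter, K. (2001). Correlations between periodic orbits and their rôle in spectral statistics. *Phys. Scr.* T90, 128–133.

Tanner, G. (2001). Unitary-stochastic matrix ensembles and spectral statistics. *J. Phys. A* 34, 8485–8500.

Zhandry, M. (2019). How to record quantum queries, and applications to quantum indifferentiability. *CRYPTO 2019*, 239–268.
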